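\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem*{remark*}{Remark}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{The Chv\'atal--Sankoff problem for large alphabets:\\ the second-order term}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\gamma_k$ be the limit of the normalized length of the longest common subsequence of two uniform random words over $k$ letters. Kiwi, Loebl and Matou\v{s}ek proved that $\gamma_k\sim 2/\sqrt k$. We show that $\gamma_k=2/(1+\sqrt k)+\mathcal{O}(k^{-3/2}\log^{15}k)$, so that the next term is $-2/k$, and that $\gamma_k\le 2/\sqrt k-1/k$ for every $k$. The proof adds sources to the model, as is done for Hammersley processes, and measures the failure of stationarity by an exact non-asymptotic formula.
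\end{abstract}

\section{Introduction}

Let $k\ge2$ and let $X=(X_i)_{i\ge1}$, $Y=(Y_j)_{j\ge1}$ be two independent words of i.i.d.\ uniform letters in $\{1,\dots,k\}$. A \emph{match} is a point $(i,j)$ such that $X_i=Y_j$. We call $i$ its column and $j$ its row. A \emph{chain} is a sequence of matches that increases strictly in both coordinates. We put
$$
L(m,n)=\max\{r;\ \text{there is a chain of $r$ matches in }[1,m]\times[1,n]\}.
$$
Thus $L(m,n)$ is the length of the longest common subsequence of $X_1\cdots X_m$ and $Y_1\cdots Y_n$. Chv\'atal and Sankoff \cite{CS} observed that, by superadditivity,
$$
\gamma_k:=\lim_{n\to\infty}\frac{\E[L(n,n)]}{n}=\sup_{n\ge1}\frac{\E[L(n,n)]}{n}.
$$
The value of $\gamma_k$ is not known for any $k\geq 2$. For large alphabets the first order was conjectured by Sankoff and Mainville \cite{SM} and established by Kiwi, Loebl and Matou\v{s}ek \cite{KLM}:
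\begin{equation}\label{eq:KLM}
\gamma_k=\frac{2+\mathrm{o}(1)}{\sqrt k}.
\end{equation}

There is a natural prediction that goes further. Each point is a match with probability $1/k$. If these events were independent, the limit would be exactly $2/(1+\sqrt k)$, by a theorem of Sepp\"al\"ainen \cite{Sepp}. For $k=2$ this is the value known as the Arratia--Steele conjecture \cite{Steele}, which Lueker \cite{Lueker} disproved. Nevertheless, the simulations and cavity computations of Boutet de Monvel \cite{BdM1,BdM2} suggest that the two constants differ by a quantity of order only $k^{-3/2}$ when $k$ is large. To our knowledge no term beyond \eqref{eq:KLM} had been proved. We establish the predicted accuracy, up to a logarithmic factor on one side.

\begin{theo}[Large alphabets]\label{Th:Main}
There is an absolute constant $C$ such that for every $k\ge2$
\begin{equation}\label{eq:Main}
-\frac{C}{k^{3/2}}\ \le\ \gamma_k-\frac{2}{1+\sqrt k}\ \le\ \frac{C(\log k)^{15}}{k^{3/2}}.
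\end{equation}
In particular $\gamma_k=\dfrac{2}{\sqrt k}-\dfrac2k+\mathcal{O}\big(k^{-3/2}(\log k)^{15}\big)$.
\end{theo}

The first step of the proof gives an explicit bound, which holds at every size and even if one of the words is chosen adversarially.

\begin{theo}[Arbitrary alphabets]\label{Th:Explicit}
For every $k\geq 2$, every $m,n\geq 1$ with $n\le km$, and every realization of $X$,
\begin{equation}\label{eq:Explicit}
\E[L(m,n)\mid X]\le 2\sqrt{\frac{mn}{k}}-\frac nk.
\end{equation}
In particular $\gamma_k\le 2/\sqrt k-1/k$.
\end{theo}

\paragraph{Strategy and plan of the paper.}
We start from the method used by Gerin \cite{Gerin} for multiset permutations. One adds \emph{sources} of adjustable intensity to a Hammersley-type process, uses stationarity to get estimates that hold at finite size and uniformly in the parameters, and then optimizes the intensity. Sources and sinks were developed by Cator and Groeneboom \cite{CG}; their Bernoulli version is in \cite{BEGG}.

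Here the rows are strongly dependent, since each of them is one of $k$ fixed sets, and we have no stationary measure. We therefore put the sources \emph{after} the last row, where they are independent of both words. In Section \ref{Sec:Sources} we show that a trace of stationarity survives: the number of columns at which a further row could improve the optimum is exactly geometric, whatever the words are. This proves Theorem \ref{Th:Explicit}. In Section \ref{Sec:Formula} we obtain an exact formula in which the whole effect of the dependence is a single error term $\Delta_s$. An upper bound on $\Delta_s$ gives the left inequality of \eqref{eq:Main} in Section \ref{Sec:Lower}. A lower bound on $\Delta_s$ requires the estimates on optimal paths of Section \ref{Sec:Estimates}, and is proved in Section \ref{Sec:Upper}.

\paragraph{Beyond the second order.}
We do not determine the sign of $\gamma_k-2/(1+\sqrt k)$, which is negative in simulations, and we do not prove that the exponent $3/2$ is optimal. The logarithmic factor in \eqref{eq:Main} is presumably an artefact. Proposition \ref{prop:Formula} turns these questions into questions about $\Delta_s$.

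\paragraph{Comparison with earlier work.}
\begin{itemize}
\item[-] The proof of \eqref{eq:KLM} compares small boxes with uniform permutations. In view of \cite{BDJ}, cutting the words into boxes of side at most $k$ should cost at least a constant times $k^{-5/6}$ per letter, which hides the term $1/k$. We use this comparison only for a rough estimate, in Lemma \ref{lem:Boxes}.
\item[-] For small $k$ there are numerical bounds, obtained from automata and counting arguments; see \cite{Dancik,Lueker}. For instance $0.788\le\gamma_2\le0.8263$ by \cite{Lueker}. Theorem \ref{Th:Explicit} is not competitive for the smallest alphabets.
\item[-] Particle systems have been applied to common subsequences by Bukh and Cox \cite{BC}, who computed the constant when one word is periodic, and by Tiskin \cite{Tiskin} for $k=2$.
\item[-] The bound \eqref{eq:Explicit} has the same form as the bound $2\sqrt{xt\lambda}-x\lambda$ obtained in \cite{Gerin} for independent Poisson rows.
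\end{itemize}

\section{Preliminaries: adding sources}\label{Sec:Sources}

\begin{remark*}
Intervals are intervals of integers. The letters $C,c$, when they denote real numbers, are positive absolute constants that may change from line to line. We write $\E[\,\cdot\,;E]$ for the expectation restricted to an event $E$.
\end{remark*}

Fix $\alpha\in(0,1)$ and a number of rows $s\ge0$. Let $(\zeta_i)_{i\ge1}$ be i.i.d.\ $\mathrm{Bernoulli}(\alpha)$ variables, independent of the words. Column $i$ carries a \emph{source} if $\zeta_i=1$. A \emph{configuration} consists of the columns $(X_i,\zeta_i)_{i\ge1}$ and of the rows $(Y_j)_{j\le s}$. For integers $x\ge0$ we put
$$
Z(x)=\sum_{i\le x}\zeta_i,\qquad H(x)=L(x,s)-Z(x),\qquad M=\max_{x\ge0}H(x),\qquad \Psi(s)=\E[M].
$$
Up to a shift, $H(x)$ is the score of a chain which stops at column $x$ and then collects all the remaining sources. For $r\ge0$ let
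$$
\M_r=\{x\ge0;\ H(x)\ge M-r\}.
$$
As $M\ge H(0)=0$ and $H\le s-Z$, the set $\M_r$ lies to the left of the $(s+r+1)$-th source. In particular $\max\M_r$ has finite moments of all orders.

A \emph{path} is a chain using rows at most $s$, together with an \emph{endpoint} $e\ge0$ that is at least as large as all its columns. Its \emph{value} is its number of matches minus $Z(e)$. The maximal value is $M$, and paths of value $M$ are called \emph{geodesics}. Their endpoints belong to $\M_0$.

The set of \emph{tight} columns and the number of distinct letters they carry are
$$
A=\{i\ge1;\ i-1\in\M_0,\ \zeta_i=0\},\qquad D=\mathrm{card}\{X_i;\ i\in A\}.
$$
Add the row $s+1$. The best path having a match $(i,s+1)$ has value $H(i-1)+1-\zeta_i$. Hence the maximum increases by one if $Y_{s+1}$ is the letter of a tight column, and does not change otherwise. Therefore
\begin{equation}\label{eq:Increment}
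\Psi(0)=0,\qquad \Psi(s+1)-\Psi(s)=\frac{\E[D]}{k},
\end{equation}
where $D$ is computed with $s$ rows. This also holds conditionally on $X$.

The following lemma is our substitute for stationarity.

\begin{lem}[Flipping a source]\label{lem:Flip}
Fix $X$ and $Y$. For every non-negative function $\phi$ on finite sets of columns,
\begin{equation}\label{eq:Flip}
\E\Big[\sum_{i\in A}\phi\big(A\cap[1,i-1]\big)\Big]=\frac{1-\alpha}{\alpha}\,\E[\phi(A)].
\end{equation}
In particular $\P(|A|\ge r)=(1-\alpha)^r$ for every $r\geq 0$, and $\E[|A|]=(1-\alpha)/\alpha$.
\end{lem}

\begin{proof}
Fix $i\geq 1$. If $i\in A$, change $\zeta_i$ from $0$ to $1$. This leaves $H$ unchanged on $[0,i-1]$ and lowers it by one on $[i,\infty)$. In the new configuration the last maximizer is $i-1$ and the set of tight columns is $A\cap[1,i-1]$.

Conversely, suppose that the last maximizer is $i-1$. Then $H(i)<H(i-1)$, which forces $\zeta_i=1$ because $L(\cdot,s)$ is non-decreasing. Removing this source does not change $M$ and makes $i$ tight. We thus have a bijection, and
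$$
\E\big[\phi(A\cap[1,i-1]);\ i\in A\big]=\frac{1-\alpha}{\alpha}\,\E\big[\phi(A);\ \max\M_0=i-1\big].
$$
Summing over $i$ gives \eqref{eq:Flip}. The choice $\phi(A)=\one_{|A|=r}$ yields $\alpha\P(|A|>r)=(1-\alpha)\P(|A|=r)$, that is $\P(|A|\ge r+1)=(1-\alpha)\P(|A|\ge r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:Explicit}]
We work conditionally on $X$. Since $D\le|A|$, eq.\eqref{eq:Increment} and Lemma \ref{lem:Flip} give
$$
\E[L(m,n)\mid X]\le\alpha m+\E[M\mid X]\le\alpha m+\frac{n(1-\alpha)}{k\alpha},
$$
where $M$ is computed with $n$ rows. By continuity the resulting inequality also holds for $\alpha=1$. Take $\alpha=\sqrt{n/(km)}$.
\end{proof}

\section{Inserting a column: an exact formula}\label{Sec:Formula}

The only loss in the last proof comes from letters that are repeated in $A$. To count them we introduce two sets of letters for each $x\ge0$:
\begin{itemize}
\item $V_x=\{X_i;\ i\in A,\ i\le x\}$;
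\item $U_x$ is the set of letters $c$ such that $M$ increases when a new column, with letter $c$ and no source, is inserted just after position $x$.
\end{itemize}
Such an insertion increases $M$ by one if $c\in U_x$, and does not change it otherwise. We put
$$
\beta(\alpha)=\frac{1-\alpha}{1+(k-1)\alpha},\qquad
\Delta_s=\frac1{k^2}\,\E\Big[\sum_{x\in\M_0}\big(|U_x|\,|V_x|-k\,|U_x\cap V_x|\big)\Big].
$$
The function $\beta$ is decreasing, and its fixed point is $\alpha_\star=1/(1+\sqrt k)$.

\begin{prop}\label{prop:Formula}
For every $k\ge2$, $\alpha\in(0,1)$ and $s\ge0$,
\begin{equation}\label{eq:Formula}
\Psi(s+1)-\Psi(s)=\beta(\alpha)\,(1-\alpha\Delta_s).
\end{equation}
\end{prop}

With independent matches the increment would be exactly $\beta(\alpha)$. The term $\Delta_s$ compares the overlap of $U_x$ and $V_x$ with that of two independent uniform sets of the same sizes.

\begin{proof}
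Fix $i\ge1$ and put $x=i-1$. Deleting column $i$ gives a configuration $\omega'$ which has the original law and is independent of $(X_i,\zeta_i)$. We mark with a prime the quantities attached to $\omega'$. We have $H=H'$ on $[0,x]$, and $M=M'+\one_{X_i\in U'_x}$ if $\zeta_i=0$. Hence
$$
i\in A\quad\Longleftrightarrow\quad \zeta_i=0,\quad x\in\M_0',\quad X_i\notin U'_x,
$$
and in that case $V_x=V'_x$. Averaging over $(X_i,\zeta_i)$ and summing over $i$, we get
\begin{align}
\E\Big[\sum_{i\in A}\one_{X_i\in V_{i-1}}\Big]&=(1-\alpha)\,\E\Big[\sum_{x\in\M_0}\frac{|V_x\setminus U_x|}{k}\Big],\label{eq:Ins1}\\
\E\Big[\sum_{i\in A}|V_{i-1}|\Big]&=(1-\alpha)\,\E\Big[\sum_{x\in\M_0}|V_x|\Big(1-\frac{|U_x|}{k}\Big)\Big].\label{eq:Ins2}
\end{align}
Put $\rho=(1-\alpha)/\alpha$. The left-hand side of \eqref{eq:Ins1} is $\E[|A|-D]=\rho-\E[D]$. The left-hand side of \eqref{eq:Ins2} is $\rho\,\E[D]$, by Lemma \ref{lem:Flip} with $\phi$ the number of distinct letters. Subtracting $1/k$ times \eqref{eq:Ins2} from \eqref{eq:Ins1} gives
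$$
\rho-\E[D]-\frac\rho k\,\E[D]=(1-\alpha)\Delta_s.
$$
Solving for $\E[D]/k$ and using \eqref{eq:Increment} proves \eqref{eq:Formula}.
\end{proof}

\section{Proof of Theorem \ref{Th:Main}: the lower bound}\label{Sec:Lower}

Let $R$ be the number of $x\in\M_0$ such that $\zeta_{x+1}=1$, so that $|\M_0|=|A|+R$.

\begin{lem}\label{lem:R}
If $\alpha\le1/10$ then $\P(R>r)\le2e^{-r/10}$ for every integer $r\geq 1$.
\end{lem}

\begin{proof}
Fix $X,Y$ and an integer $t\geq 0$. On the event $\{R>r,\ |A|\le t\}$ list the maximizers in increasing order. Let $S\subset\{1,\dots,t+r\}$ be the set of ranks of the first $r$ maximizers that are followed by a source. Remove these $r$ sources. Since there is another maximizer to their right, the new maximum is exactly $M+r$.

For a given $S$ this operation is injective. Indeed the new configuration determines $M$. We can then rebuild the old sources from left to right: when the old function $H$ is at level $M$ for the $j$-th time and $j\in S$, we put a source in the next column; all other columns are copied. Each removal multiplies probabilities by $(1-\alpha)/\alpha$. Summing over $S$,
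$$
\P(R>r,\ |A|\le t)\le\binom{t+r}{r}\Big(\frac{\alpha}{1-\alpha}\Big)^r.
$$
For $t=\lfloor r/(10\alpha)\rfloor$ this is at most $\big(e(\alpha+0.1)/(1-\alpha)\big)^r\le e^{-r/10}$. Moreover $\P(|A|>t)=(1-\alpha)^{t+1}\le e^{-r/10}$ by Lemma \ref{lem:Flip}.
\end{proof}

\begin{lem}\label{lem:DeltaUp}
If $\alpha\le1/10$ then $\alpha\Delta_s\le C/k$ for every $s$.
\end{lem}

\begin{proof}
A maximizer is followed either by a tight column or by a source. Thus
$$
\sum_{x\in\M_0}|V_x|\le\sum_{i\in A}|V_{i-1}|+R\,|A|.
$$
Together with \eqref{eq:Ins2} this gives
$$
(1-\alpha)k\Delta_s\le\frac{1-\alpha}{k}\,\E\Big[\sum_{x\in\M_0}|U_x||V_x|\Big]
=(1-\alpha)\E\Big[\sum_{x\in\M_0}|V_x|\Big]-\E\Big[\sum_{i\in A}|V_{i-1}|\Big]\le\E\big[R\,|A|\big].
$$
By the Cauchy--Schwarz inequality and Lemmas \ref{lem:Flip} and \ref{lem:R}, the last term is at most $C/\alpha$.
\end{proof}

\begin{proof}[Proof of the lower bound in \eqref{eq:Main}]
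We may assume that $k$ is large, and we keep it fixed. Choose $\alpha=\gamma_k/2$. Then $\alpha>0$, and $\alpha\le1/10$ by Theorem \ref{Th:Explicit}.

The square $[1,x+n]^2$ contains an $x\times n$ box followed by an $n\times x$ box. By symmetry $2\E[L(x,n)]\le\gamma_k(x+n)$. With $s=n$ rows this says that $\E[H(x)]\le\alpha n$ for every $x$. Put $x_n=\lceil2n/\alpha\rceil$. We have
$$
M\le\max_{x\le x_n}H(x)+(n-Z(x_n))^+.
$$
By Lemma \ref{lem:McD} the first term has expectation at most $\alpha n+\mathrm{o}(n)$ as $n\to\infty$. The second one has expectation $\mathrm{o}(n)$, by the law of large numbers. Hence $\Psi(n)\le\alpha n+\mathrm{o}(n)$.

On the other hand, Proposition \ref{prop:Formula} and Lemma \ref{lem:DeltaUp} give $\Psi(n)\ge\theta\beta(\alpha)n$, with $\theta=1-C/k>0$. So $\alpha\ge\theta\beta(\alpha)$. If $\alpha\le\alpha_\star$ then $\beta(\alpha)\ge\alpha_\star$. In all cases, therefore, $\alpha\ge\theta\alpha_\star$, that is
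$$
\gamma_k\ge\Big(1-\frac Ck\Big)\frac{2}{1+\sqrt k}.\qedhere
$$
\end{proof}

\section{Geodesics: non-asymptotic estimates}\label{Sec:Estimates}

From now on $k$ is larger than a suitable absolute constant, and
$$
q=\sqrt k,\qquad N=\log k,\qquad \alpha=\alpha_\star=\frac1{1+q},\qquad w=\lceil qN^5\rceil,\qquad n_0=k^6,\qquad s\le k^4.
$$
Write $Z(I)$ for the number of sources in an interval $I$. Let $\cS$ be the event that
\begin{equation}\label{eq:S}
\big|Z(I)-\alpha|I|\big|\le16\sqrt{N\alpha|I|}\qquad\text{for all intervals }I\subset[1,2n_0]\text{ with }|I|\ge w.
\end{equation}
Chernoff's inequality and a union bound give $\P(\cS^c)\le k^{-60}$. On $\cS$ we have $Z(n_0)\ge s+3$, so that $\M_2\subset[0,n_0)$.

\subsection{Chains in boxes}

An $a\times b$ \emph{box} is a product $B$ of an interval of $a$ columns and an interval of $b$ rows. We denote by $L(B)$ the length of its longest chain, and we put $\lambda(B)=2\sqrt{ab}/q$.

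\begin{lem}\label{lem:Boxes}
There is an event $\cB$, with $\P(\cB^c)\le k^{-60}$, on which every $a\times b$ box $B\subset[1,2n_0]\times[1,s]$ satisfies
\begin{align}
L(B)&\le\lambda(B)+C\big(\sqrt{N\lambda(B)}+N\big),\label{eq:B1}\\
L(B)&\ge(1-CN^{-2})\,\lambda(B)\qquad\text{if }w\le a\le b\le Na.\label{eq:B2}
\end{align}
\end{lem}

\begin{proof}
There are at most $4k^{20}$ boxes, and $\lambda(B)\ge N^5$ in \eqref{eq:B2}. By Lemma \ref{lem:Tal} with $u=90N$, it is enough to prove that $\E[L(B)]\le\lambda(B)$ for all boxes and that $\E[L(B)]\ge(1-CN^{-2})\lambda(B)$ for the boxes in \eqref{eq:B2}.

The first bound is Theorem \ref{Th:Explicit} if $b\le ka$, and follows from $L(B)\le a$ otherwise.

For the second one we reduce to permutations, as in \cite{KLM}. Put $t=\lfloor\sqrt{ab}/(qN^3)\rfloor\geq 1$, $a'=\lfloor a/t\rfloor$ and $b'=\lfloor b/t\rfloor$. Then
$$
q\le a'\le b'\le qN^4,\qquad \mu:=a'b'/k\ge N^6/2,\qquad \mu\le4N^6,\qquad \E[L(B)]\ge t\,\E[L(a',b')].
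$$
In an $a'\times b'$ box, the number $\nu_0$ of matches has mean $\mu$. Its variance is at most $\mu$, because matches are pairwise independent. Let $\nu$ be the number of letters that occur exactly once in each of the two words of the box. Then $\nu\le\nu_0$ and $\E[\nu_0-\nu]\le\mu(a'+b')/k\le1$. Consequently
$$
\E[\sqrt\nu]\ge\sqrt\mu-\frac{\E[|\nu-\mu|]}{\sqrt\mu}\ge\sqrt\mu-2.
$$
Given the first word and the letter counts of the second, these $\nu$ letters appear in the second word in uniform random order. By Lemma \ref{lem:BDJ} and Jensen's inequality,
$$
\E[L(a',b')]\ge2\E[\sqrt\nu]-C\mu^{1/6}\ge(1-CN^{-2})\,2\sqrt\mu.
$$
Finally $2t\sqrt\mu\ge(1-C/q)\lambda(B)$.
\end{proof}

\subsection{Geodesics are not steep}

A path with endpoint $e$ \emph{passes through} $(x,y)$, where $0\le x\le e$ and $0\le y\le s$, if each of its matches lies in $[1,x]\times[1,y]$ or in $(x,e]\times(y,s]$. The proof of (ii) below is a dyadic argument of a kind that is standard in last-passage percolation; see for example \cite{BSS}.

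\begin{lem}\label{lem:Steep}
On $\cS\cap\cB$ every geodesic, with endpoint $e$ say, has the following properties.
\begin{itemize}
\item[(i)] If it passes through $(x,y)$ then $s-y\le256\max\{e-x,w\}$.
\item[(ii)] It has at most $CN^5$ matches in any $w$ consecutive columns.
\end{itemize}
\end{lem}

\begin{proof}
(i) Put $a=e-x$ and $b=s-y$, and assume that $b\ge w$. After $(x,y)$ we could instead follow a longest chain of $(x,x+b]\times(y,s]$ and stop at $x+b$. By \eqref{eq:B2} and \eqref{eq:S} this adds at least $b/(2q)$ to the value. By \eqref{eq:B1} the actual continuation adds at most
$$
\frac{4\sqrt{ab}}{q}+CN\le\frac{4\sqrt{ab}}{q}+\frac b{4q}.
$$
Optimality gives $b\le16\sqrt{ab}$, that is $b\le256a$.

(ii) Consider the columns $(x,x+w]$, with $x<e$. For $z\le e$ let $y(z)$ be the row of the last match of the geodesic in columns at most $z$, with $y(z)=0$ if there is none. The geodesic passes through $(z,y(z))$. Put
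$$
a_0=e-x,\qquad a_{t+1}=\lceil a_t/2\rceil,\qquad B_t=(x,x+a_t]\times\big(y(x),y(x+a_t)\big],
$$
and let $b_t$ be the height of $B_t$. The part of the geodesic in $B_t$ is a longest chain of this box. Let $T$ be the first index with $a_T\le4w$. Then $T\le CN$, and $B_T$ contains all the matches to be counted. By \eqref{eq:B1} it suffices to prove that $b_T\le Cw$. If $T=0$ this follows from (i).

Otherwise put $\sigma_t=b_t/a_t$, so that $\sigma_0\le256$ by (i). We claim that, for $t<T$,
\begin{equation}\label{eq:Slope}
\sigma_t\le N\quad\Longrightarrow\quad\sigma_{t+1}\le\max\{2,\ (1+C/N)\sigma_t\}.
\end{equation}
This is clear if $\sigma_t\le1$, because $\sigma_{t+1}\le2\sigma_t$. If $1\le\sigma_t\le N$, write $b_{t+1}=\theta b_t$. The part of the geodesic in $B_t$ lies in two boxes of width at most $a_{t+1}$, with heights $\theta b_t$ and $(1-\theta)b_t$. Apply \eqref{eq:B2} to $B_t$ and \eqref{eq:B1} to these two boxes, and divide by $\lambda(B_t)\ge N^5$. As $a_{t+1}/a_t\le1/2+1/w$, we find
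$$
1-CN^{-2}\le\sqrt{\theta/2}+\sqrt{(1-\theta)/2}.
$$
Squaring twice gives $\theta(1-\theta)\ge1/4-CN^{-2}$, hence $\theta\le1/2+C/N$. Since $\sigma_{t+1}\le2\theta\sigma_t$, this proves \eqref{eq:Slope}.

By induction, $\sigma_t\le256(1+C/N)^{t}$ for all $t\le T$; this bound stays below an absolute constant, and so below $N$. Thus $b_T\le Cw$.
\end{proof}

\subsection{Near-maximizers}

Let $K$ be the least number of intervals of $w$ integers that cover $\M_2$, and let $d=\max\M_2-\min\M_2$. Part (ii) below is a ``twin peaks'' estimate, in the terminology of \cite{CHHM}. The proof uses only the randomness of the sources.

\begin{lem}\label{lem:Peaks}
\begin{itemize}
\item[(i)] $\P(K>N^2)\le k^{-55}$.
\item[(ii)] For every integer $v$ with $w\le v\le n_0$ we have $\P(d\ge v,\ \cS)\le C\sqrt{Nq/v}$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $X$ and $Y$. Let $I$ be an interval of $v\ge w$ columns and let $1\le j\le\sqrt{\alpha v/N}$. Let $\zeta^+$ be obtained from $\zeta$ by adding $j$ sources at uniformly chosen free columns of $I$. We first check that for every set $E$ of source sequences
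\begin{equation}\label{eq:Add}
\P\big(\zeta^+\in E,\ Z(I)\le\alpha v+16\sqrt{N\alpha v}\big)\le C\,\P(\zeta\in E).
\end{equation}
Given $Z(I)=n$, the sources of $\zeta^+$ in $I$ form a uniform set of size $n+j$. So it is enough to bound $\P(Z(I)=n)/\P(Z(I)=n+j)$. With $\eta=17\sqrt{N/(\alpha v)}$ we have $n+j\le(1+\eta)\alpha v$, and this ratio equals
$$
\prod_{t=1}^{j}\frac{(n+t)(1-\alpha)}{(v-n-t+1)\alpha}\le(1+2\eta)^j\le e^{34}.
$$
Inequality \eqref{eq:Add} also holds for $I=(\tau,\tau+v]$, on the event $\{\tau<\infty\}$, if $\tau$ is a stopping time for $(\zeta_i)$. Indeed the value of $\tau$ is not affected by the operation.

For an integer level $h$, let $\tau^h_1$ be the first $x$ with $H(x)\ge h$, and let $\tau^h_{b+1}$ be the first $x\ge\tau_b^h+w$ with $H(x)\ge h$. These are stopping times. The number $K^h$ of finite ones is the least number of intervals of $w$ integers that cover $\{H\ge h\}$. It is non-increasing in $h$, and $K=K^{M-2}$.

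(i) On the event $\{M=h+2,\ K^h\ge b\}\cap\cS$ add three sources in $(\tau^h_b,\tau^h_b+w]$. The function $H$ does not increase anywhere, is unchanged up to $\tau_b^h$, and is smaller than $h$ from $\tau_b^h+w$ on. The new configuration therefore satisfies $K^h=b$ and $h\le M\le h+2$. Using \eqref{eq:Add} and summing over $h$,
$$
p_b:=\P(K\ge b,\ \cS)\le C\sum_{t=0}^2\P(K^{M-t}=b).
$$
Since $K^{M-t}\le K$ for $t\le2$, it follows that $\sum_{b'\ge b}p_{b'}\le C\P(K\ge b)\le C(p_b+\P(\cS^c))$. The sequence $(p_b)$ is non-increasing, so $p_{b+t_0}\le(p_b+\P(\cS^c))/2$ for an absolute integer $t_0$. Iterating, $\P(K>N^2)\le2^{-cN^2}+2\P(\cS^c)$.

(ii) Put $G^h=\max\{H(x);\ x\ge\tau^h_1+v\}$. On $\{M=h+2,\ d\ge v\}\cap\cS$ we have $h\le G^h\le h+2$. Add $j$ sources in $(\tau_1^h,\tau_1^h+v]$. The new maximum lies in $[h,h+2]$, and $G^h$ decreases by exactly $j$. Thus, for each $1\le j\le\sqrt{\alpha v/N}$,
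$$
\P(d\ge v,\ \cS)\le C\sum_h\P\big(h\le M\le h+2,\ \ h-j\le G^h\le h+2-j\big).
$$
A given configuration belongs to the event on the right for at most nine pairs $(h,j)$. Summing over $j$ proves (ii).
\end{proof}

We collect what is needed below. Let $\Theta$ be the largest number of matches $(i,j)$ with $i-1\in\M_2$ that lie on a single geodesic. Let $\cG=\cS\cap\cB\cap\{K\le N^2\}$. Then $\P(\cG^c)\le k^{-50}$, and
\begin{equation}\label{eq:Good}
|\M_2|\le CqN^7\quad\text{and}\quad\Theta\le CN^7\qquad\text{on }\cG.
\end{equation}
Lemma \ref{lem:Peaks}(ii) gives
\begin{equation}\label{eq:Diam}
\P(d>q^3,\ \cG)\le\frac{C\sqrt N}{q},\qquad \E\big[\min\{d,q^3\};\ \cG\big]\le C\sqrt N\,q^2.
\end{equation}
Finally, $\max\M_2$ is smaller than the position of the $(s+3)$-th source, whose fourth moment is at most $Ck^{18}$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Bad}
\E\big[(s+1)(1+\max\M_2)^2;\ \cG^c\big]\le Ck^{-12}.
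\end{equation}

\section{Conclusion: proof of the upper bound in Theorem \ref{Th:Main}}\label{Sec:Upper}

\begin{prop}\label{prop:DeltaLow}
For $\alpha=\alpha_\star$ and every $s\le k^4$ we have $\Delta_s\ge-CN^{15}/q$.
\end{prop}

\begin{proof}
Call a column \emph{pivotal} if every geodesic has a match in it. Let $\cP$ be the set of pairs of columns $i<i'$ such that
$$
X_i=X_{i'},\qquad \zeta_i=\zeta_{i'}=0,\qquad i-1\in\M_1,\qquad i'-1\in\M_1,\qquad i'\text{ is pivotal}.
$$
Suppose that we insert, just after some $x\in\M_0$, a column with no source and with a letter in $U_x\cap V_x$. The maximum increases by one, while $H$ is unchanged on $[0,x]$. The new column $i'=x+1$ is then pivotal, and it is the second element of a pair in $\cP$. Arguing as for \eqref{eq:Ins1}, we obtain
$$
-(1-\alpha)\Delta_s\le\frac{1-\alpha}{k}\,\E\Big[\sum_{x\in\M_0}|U_x\cap V_x|\Big]\le\E[|\cP|].
$$
It remains to prove that $\E[|\cP|]\le CN^{15}/q$. We write $\cP=\cP_1\cup\cP_2$, where $\cP_2$ consists of the pairs in which $i$ is pivotal too. All the counts below are at most $(s+1)(1+\max\M_2)^2$, so the contribution of $\cG^c$ is negligible by \eqref{eq:Bad}.

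\medskip
\noindent{\bf Pairs in $\cP_1$: deleting a column.}
Let $(i,i')\in\cP_1$, and let $\omega'$ be obtained by deleting column $i$. Some geodesic avoids this column, so $M'=M$ and every geodesic of $\omega'$ comes from a geodesic of the original configuration. Hence, in $\omega'$, the column $i''=i'-1$ is pivotal. Moreover $H'(i-1)=H(i-1)$ and $H'(i''-1)\ge H(i'-1)-1$, so that both $i-1$ and $i''-1$ belong to $\M'_2$.

There are at most $|\M_2'|\,\Theta'$ pairs $(i,i'')$ with these properties. For fixed $i$ the configuration $\omega'$ has the original law and is independent of $X_i$, which must equal the letter of $i''$. Therefore, by \eqref{eq:Good},
$$
\E[|\cP_1|]\le\frac1k\,\E\big[|\M_2|\,\Theta\big]\le\frac{CN^{14}}{q}.
$$

\medskip
\noindent{\bf Pairs in $\cP_2$: deleting a column and a row.}
We may assume that $s\ge1$. Let $\mathcal{T}$ be the set of triples $(i,i',j)$ such that $(i,i')\in\cP_2$, the point $(i',j)$ is a match of some geodesic, and $s-j<256q^3$.

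A geodesic containing $(i',j)$ passes through $(i'-1,j-1)$, and its endpoint is within distance $d$ of $i'-1$. By Lemma \ref{lem:Steep}(i), on $\cG\cap\{d\le q^3\}$ each pair of $\cP_2$ therefore extends to a triple of $\mathcal T$. In any case $|\cP_2|\le\Theta^2$. So \eqref{eq:Good} and \eqref{eq:Diam} give
$$
\E[|\cP_2|]\le\E[|\mathcal T|]+\frac{CN^{15}}{q}.
$$

Let $(i,i',j)\in\mathcal T$, put $(x,y)=(i'-1,j-1)$, and let $\omega'$ be obtained by deleting column $i'$ and row $j$. It has $s-1$ rows. Since $i'$ is pivotal we have $M'\le M-1$. Removing $(i',j)$ from a geodesic shows that $M'=M-1$, and that some geodesic of $\omega'$ passes through $(x,y)$. Conversely, every such geodesic extends by the match $(i',j)$ to a geodesic of the original configuration, and so it uses column $i$. Finally $H'\ge H-1$ on $[0,x]$. Thus $\omega'$ satisfies:
\begin{itemize}
\item[(a)] $x\in\M'_2$, some geodesic passes through $(x,y)$, and $(s-1)-y<256q^3$;
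\item[(b)] $i-1\in\M'_2$, and every geodesic passing through $(x,y)$ uses column $i$.
\end{itemize}
For fixed $(i',j)$, the configuration $\omega'$ has the original law with $s-1$ rows and is independent of $(X_{i'},Y_j)$. Both of these letters must equal $X_i$, which has probability $k^{-2}$. Hence $\E[|\mathcal T|]$ is at most $k^{-2}$ times the expected number of triples $(x,y,i)$ satisfying (a) and (b) in a configuration with $s-1$ rows.

We count these triples on $\cG$. There are at most $CqN^7$ choices of $x$. By Lemma \ref{lem:Steep}(i), there are then at most $C(w+\min\{d,q^3\})$ choices of $y$. Given $(x,y)$, there are at most $\Theta\le CN^7$ choices of $i$. Using \eqref{eq:Diam},
$$
\E[|\mathcal T|]\le\frac{C}{q^4}\times qN^7\times\big(w+\sqrt Nq^2\big)\times N^7\le\frac{CN^{15}}{q}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:Main}]
Take $n=k^4$ and $\alpha=\alpha_\star$. Since $\beta(\alpha)=\alpha\le1/q$, Propositions \ref{prop:Formula} and \ref{prop:DeltaLow} give
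\begin{equation}\label{eq:PsiUp}
\frac{\Psi(n)}{n}\le\alpha+\frac{CN^{15}}{q^3}.
\end{equation}
We pass to the limit by a block argument, in the spirit of Alexander \cite{Alexander}. For $m\geq 1$,
$$
L(mn,mn)=\max_{0=x_0\le\dots\le x_m=mn}\ \sum_{t=1}^mL\big((x_{t-1},x_t]\times((t-1)n,tn]\big).
$$
By definition of $\Psi$ we have $\E[L(x,n)]\le\Psi(n)+\alpha x$ for all $x$. Each of the sums above thus has expectation at most $m\Psi(n)+\alpha mn$. Each is a function of $2mn$ independent letters, and changes by at most one when a letter is changed. There are at most $\binom{mn+m}{m}\le(e(n+1))^m$ sums. Apply Lemma \ref{lem:McD}, divide by $mn$ and let $m\to\infty$:
$$
\gamma_k\le\alpha+\frac{\Psi(n)}{n}+\sqrt{\frac{\log(e(n+1))}{n}}.
$$
The last term is at most $C\sqrt N/k^2$. Together with \eqref{eq:PsiUp} this yields
$$
\gamma_k\le\frac{2}{1+\sqrt k}+\frac{C(\log k)^{15}}{k^{3/2}}
$$
for large $k$. Increasing $C$ covers the remaining values of $k$.
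\end{proof}

\appendix
\section{Standard estimates}

The first lemma is the usual maximal form of the bounded differences inequality.

\begin{lem}[See \cite{BLM}, Sections 2.5 and 6.1]\label{lem:McD}
Let $f_1,\dots,f_Q$ be functions of $v$ independent random variables. Suppose that each of them changes by at most one when a single variable is changed. Then
$$
\E\Big[\max_{t\le Q}\big(f_t-\E[f_t]\big)\Big]\le\sqrt{\tfrac12\,v\log Q}.
$$
\end{lem}

\begin{lem}[Talagrand's inequality]\label{lem:Tal}
For every $k$, every box $B$ and every $u\ge1$,
$$
\P\Big(\big|L(B)-\E[L(B)]\big|>C\big(\sqrt{u\,\E[L(B)]}+u\big)\Big)\le4e^{-u}.
$$
\end{lem}

\begin{proof}
The variable $L=L(B)$ changes by at most one when a letter is changed, and the event $\{L\ge r\}$ is certified by $2r$ letters. By \cite[Th.7.7.1]{AS}, for all integers $r\ge 0$ and all $t\ge0$,
$$
\P\big(L< r-t\sqrt{2r}\big)\,\P(L\ge r)\le e^{-t^2/4}.
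$$
Let $m$ be an integer median of $L$. Taking first $r=m$, and then $r$ such that $r-t\sqrt{2r}>m$, we get $\P(|L-m|>C(\sqrt{um}+u))\le4e^{-u}$. Integration gives $|\E[L]-m|\le C(\sqrt m+1)$, and $m\le2\E[L]$ by Markov's inequality.
\end{proof}

\begin{lem}[Consequence of Th.1.2 in \cite{BDJ}]\label{lem:BDJ}
For every $n$, the longest increasing subsequence of a uniform permutation of size $n$ has expected length at least $2\sqrt n-Cn^{1/6}$.
\end{lem}

\end{document}
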